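\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
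\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\let\Re\relax\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Op}{Op}

\title[The quasineutral limit with large plasma oscillations]{The quasineutral limit with large plasma oscillations in finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the quasineutral limit of the Vlasov--Poisson system for electrons for ill-prepared data of finite regularity, in every dimension. For such data the electric field oscillates with amplitude and frequency $1/\eps$, where $\eps$ is the Debye length. Once these oscillations are filtered out, the solution converges at rate $\eps$ to a solution of the kinetic incompressible Euler equation, for as long as the latter stays smooth and Penrose stable. Grenier obtained this limit for analytic data and short times. Our proof adapts a device that Lauritsen, Lewin, and Oldenburg [arXiv:2611.22942] used in time-dependent density functional theory: we add to the pressure terms that vanish under the density constraint but compensate the loss of derivatives.
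\end{abstract}
\maketitle

\section{Introduction}
The Debye length $\eps$ of a plasma is usually tiny, and many models simply set it to zero. For electrons in a fixed uniform background of ions, this turns the Vlasov--Poisson system into the kinetic incompressible Euler equation, where the potential is the Lagrange multiplier of the constraint that the density equals one. Surveys of this \emph{quasineutral limit} are \cite{GI20,Iac26}.

Two phenomena obstruct its justification. Kinetic instabilities can grow at rate $1/\eps$. Near unstable velocity profiles they make the limit false and the limit equation ill-posed in Sobolev spaces \cite{HH15,HN16,Bar20}. In addition, general (``ill-prepared'') data of bounded energy excite plasma oscillations, in which the electric field has amplitude and frequency $1/\eps$.

Grenier \cite{Gre96} proved the limit, oscillations included, for analytic data and short times. His theorem was extended to exponentially small rough perturbations in \cite{HI17} and to the Vlasov--Maxwell system in \cite{GIRR25}. Without analyticity, large oscillations have been treated for monokinetic limits \cite{Mas01}, following \cite{Bre00}, and near symmetric monotone homogeneous equilibria in one dimension \cite{HH15}. Han-Kwan and Rousset \cite{HR16} handled general Penrose stable data of finite regularity for a screened model of ions, which has no plasma oscillations. In their introduction they single out the combination of the two phenomena for electrons and leave it open.

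Here we solve this problem on any time interval on which the limit solution is regular and stable, see Theorem~\ref{thm.main}. Our starting point is the work of Lauritsen, Lewin, and Oldenburg \cite{LLO26} on the Schr\"odinger equation with prescribed density. They overcome a loss of derivatives by adding to the potential a term that is zero when the constraint holds. We use a kinetic version of this idea, both to construct approximate solutions and to prove their stability.

Two further recent works are related. The Vlasov equation with prescribed density is solved in analytic spaces in \cite{LeB26}. The preprint \cite{Pre26} also concerns the quasineutral limit of the Vlasov--Poisson system. We have not had access to its text, so we cannot compare the results, and we use nothing from it.

\medskip
\noindent\textbf{Outline.} Section~\ref{sec.main} contains the results and a description of the method. All proofs are in Section~\ref{sec.proof}.

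\medskip
\noindent\textbf{AI declaration.} This paper, including its proofs, was written by a large language model.

\section{Main result}\label{sec.main}
Let $d\geq1$ and $\T^d=\R^d/\Z^d$. The moments of a function $g$ on $\T^d\times\R^d$ are
\[
\rho_g=\int g\,\rd v,\qquad j_g=\int vg\,\rd v,\qquad S_g=\int v\otimes v\,g\,\rd v .
\]
We study the Vlasov--Poisson system
\begin{equation}\label{eq:VP}
\left\{\begin{aligned}
&\partial_tf_\eps+v\cdot\nabla_xf_\eps-\nabla U_\eps\cdot\nabla_vf_\eps=0,\\
&-\eps^2\Delta U_\eps=\rho_{f_\eps}-1,\qquad f_\eps(0)=f^{\rm in}_\eps,
\end{aligned}\right.
\end{equation}
and its formal limit, the kinetic incompressible Euler equation
\begin{equation}\label{eq:KE}
\partial_tf+v\cdot\nabla_xf-\nabla P\cdot\nabla_vf=0,\qquad \rho_f=1 .
\end{equation}

\begin{notation}[Function spaces]
We set $\jap v=(1+|v|^2)^{1/2}$ and let $\cS^m$ be the space of real $C^m$ functions with
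\[
\norm{g}_{\cS^m}=\max_{|\alpha|\leq m}\sup_{x,v}\jap v^m|\partial^\alpha_{x,v}g|<\infty .
\]
By Sobolev embedding, we could equally use weighted Sobolev spaces. We write $|D|=\sqrt{-\Delta}$. Its negative powers are defined to vanish on constants.
\end{notation}

Taking moments of \eqref{eq:KE} gives $\nabla\cdot j_f=0$ and, up to a constant, $P=|D|^{-2}\nabla^2:S_f$.

\begin{remark}[Fixed Debye length]\label{rmk.direct}
Let $f^{\rm in}_\eps\in\cS^{d+1}$ have total mass one. It is classical that \eqref{eq:VP} has a unique maximal $C^1$ solution, which can be continued as long as $\norm{\rho_{f_\eps}}_{L^\infty}$ stays bounded \cite{UO78,Hor81}.
\end{remark}

\begin{definition}[Penrose stability]\label{def.stable}
For a regular, rapidly decaying profile $\mu(v)$ with $\int\mu=1$, let
\begin{equation}\label{eq:ell}
\boxed{\ \ell_\mu(\lambda,k)=\int_{\R^d}\frac{\mu(v)\,\rd v}{(\lambda+ik\cdot v)^2},\qquad\Re\lambda>0,\ k\in\R^d.\ }
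\end{equation}
This function extends continuously to $\Sigma=(\{\Re\lambda\geq0\}\times\R^d)\setminus\{0\}$, see Lemma~\ref{lem.symbol}. We call $\mu$
\begin{itemize}[leftmargin=*]
\item \emph{non-degenerate} if $\ell_\mu$ has no zero on $\Sigma$, and
\item \emph{stable} if, in addition, $\ell_\mu(\lambda,k)\notin(-\infty,0)$ whenever $\Re\lambda>0$.
\end{itemize}
\end{definition}

The dispersion relation of \eqref{eq:VP} around $\mu$ is $\eps^2+\ell_\mu=0$. The second condition therefore says that there is no growing mode at any wavelength \cite{Pen60}. Undamped plasma waves are allowed.

The envelope $A(t,x)\in\mathbb C$ of the oscillations will solve the linear equation found in \cite{Gre96},
\begin{equation}\label{eq:envelope}
\partial_t\Delta A+\nabla\cdot\big((j_f\cdot\nabla)\nabla A\big)=0 .
\end{equation}
This is a transport equation for $\Delta A$ with a perturbation of order zero, so it is well-posed in Sobolev spaces as long as $f$ is regular.

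\begin{theorem}[The quasineutral limit for ill-prepared data]\label{thm.main}
For every $\kappa\geq1$ there is an integer $m=m(d,\kappa)$ with the following property. Let $0<T\leq\kappa$, let $I\supset[0,T]$ be an open interval, and let $f\in C^0(I;\cS^m)$ solve \eqref{eq:KE} with $|\nabla^2P|\leq\kappa$ on $[0,T]$. Assume that $f(t,x,\cdot)$ is stable for all $(t,x)\in I\times\T^d$. Consider initial data
\begin{equation}\label{eq:data}
f^{\rm in}_\eps(x,v)=\big(f(0)+\eps f^1_\eps\big)\big(x,v-\nabla\psi_\eps(x)\big)+f^{\rm r}_\eps(x,v)
\end{equation}
made of
\begin{itemize}
\item a velocity shift: $\psi_\eps$ is real and bounded in $C^m(\T^d)$,
\item a correction: $f^1_\eps$ is bounded in $\cS^m$ and $\iint f^1_\eps=0$, and
\item a rough remainder: $f^{\rm r}_\eps\in\cS^{d+1}$, $|f^{\rm r}_\eps|\leq\eps^m\jap v^{-d-1}$ and $\iint f^{\rm r}_\eps=0$.
\end{itemize}
Let $A_\eps$ solve \eqref{eq:envelope} with $A_\eps(0)=\psi_\eps+i|D|^{-2}\rho_{f^1_\eps}$. Then, for $\eps$ small enough, the solution of \eqref{eq:VP} exists on $[0,T]$ and satisfies there, with $C$ independent of $\eps$,
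\begin{align}
\big|f_\eps\big(t,x,v+\Re(e^{it/\eps}\nabla A_\eps)\big)-f(t,x,v)\big|&\leq C\eps\jap v^{-d-1},\label{eq:conv.f}\\
\big|\eps\nabla U_\eps-\Im(e^{it/\eps}\nabla A_\eps)\big|&\leq C\eps .\label{eq:conv.U}
\end{align}
\end{theorem}

For short times, the hypotheses on $f$ can be replaced by hypotheses on the initial datum alone.

\begin{corollary}[Data with arbitrary current]\label{cor.main}
Let $f^{\rm in}\in\bigcap_m\cS^m$ have density one and satisfy
\begin{enumerate}[(i)]
\item $\ell_{f^{\rm in}(x,\cdot)}(\lambda,k)\notin(-\infty,0]$ for all $x$, $\Re\lambda\geq0$ and $k\neq0$,
\item $|\nabla_{x,v}f^{\rm in}|+|\nabla^2_{x,v}f^{\rm in}|\leq C\Delta_vf^{\rm in}$ for large $|v|$.
\end{enumerate}
Set $\psi=-|D|^{-2}\nabla\cdot j_{f^{\rm in}}$. Then there are $T>0$ and a solution $f$ of \eqref{eq:KE} with $f(0,x,v)=f^{\rm in}(x,v+\nabla\psi(x))$ such that \eqref{eq:conv.f} and \eqref{eq:conv.U} hold on $[0,T]$ for $f^{\rm in}_\eps=f^{\rm in}$, with $A_\eps(0)=\psi$.
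\end{corollary}

\begin{remark}[Maxwellians]
The corollary applies to $f^{\rm in}=(2\pi)^{-d/2}e^{-|v-u(x)|^2/2}$ for \emph{every} $u\in C^\infty(\T^d;\R^d)$. Condition (i) is the classical stability of the Maxwellian \cite{Pen60}. Condition (ii) follows from $\Delta_vf^{\rm in}=(|v-u|^2-d)f^{\rm in}$.
\end{remark}

\begin{remark}[Size of the data]
In \eqref{eq:data} we have $\rho-1=O(\eps)$ and $\nabla\cdot j=O(1)$. This is the scaling of \cite{Gre96}, in which the oscillations carry an energy of order one. No uniform bound is imposed on the derivatives of $f^{\rm r}_\eps$. Thus, near stable solutions, rough perturbations need only be polynomially small in a weighted supremum norm.
\end{remark}

\begin{remark}[What is not covered]
The integer $m$ is not explicit and grows with $\kappa$. The theorem requires stability along the limit solution, and this can be lost instantly when (ii) fails, see Remark~\ref{rmk.temperature}. We do not decide whether the limit holds in that case.
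\end{remark}

\subsection{Ideas of the proof}
The formula $P=|D|^{-2}\nabla^2:S_f$ makes the force one derivative less regular than $f$. For the screened model, Han-Kwan and Rousset recover such a derivative by showing that the linearized equation for the potential is elliptic in space-time. Here this fails. Around a profile $\mu$, the corresponding symbol is $\lambda^2\ell_\mu$, which vanishes at $\lambda=0$ for every $\mu$.

Following \cite{LLO26}, we change the formula by terms that vanish under the constraint. We use
\begin{equation}\label{eq:U}
\boxed{\ \cU[g]=|D|^{-2}\nabla^2:S_g-2|D|^{-1}\nabla\cdot j_g+\Big(\rho_g-\int_{\T^d}\rho_g\Big).\ }
\end{equation}
The second term is the regulator of \cite{LLO26}, lowered by one order. The third is needed to remove the zero at $\lambda=0$. In finite-dimensional mechanics, such a pair of terms is known as Baumgarte stabilization \cite{Bau72}. Put
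\[
\Lambda=\partial_t+|D| .
\]
If $g$ solves the Vlasov equation with some potential $U$, then $\partial_t\rho_g=-\nabla\cdot j_g$ and $\partial_tj_g=-\nabla\cdot S_g-\rho_g\nabla U$. Hence the defect $e=\rho_g-1$ obeys the damped wave equation
\begin{equation}\label{eq:key}
\Lambda^2e=|D|^2\big(\cU[g]-U\big)+\nabla\cdot(e\nabla U).
\end{equation}
So the closure $U=\cU[g]$ still propagates the constraint. Its linearization, however, has the symbol $(\lambda+|k|)^2\ell_\mu$, which is elliptic of order zero when $\mu$ is non-degenerate. The proof then has four steps.

\begin{enumerate}[1.,leftmargin=*]
\item Ellipticity solves the linearization of \eqref{eq:KE} without analyticity. This lets us build an oscillating solution of \eqref{eq:VP} up to an error $\eps^N$, for any $N$.
\item The oscillations displace particles by a distance comparable to $\eps$, so they are not a small perturbation. We remove them by a canonical transformation to the oscillation centres, a standard tool in plasma physics \cite{Dew73}.
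\item In the new frame, \eqref{eq:key} turns the linearization of \eqref{eq:VP} into an equation with symbol $(\lambda+|k|)^2(\eps^2+\ell)$. It nearly vanishes at the plasma frequency $\lambda=\pm i/\eps$. But stability means that $b=\ell^{-1/2}$ has positive real part, and $\eps^2+\ell=\eps^2\ell\,(b+i/\eps)(b-i/\eps)$. The singular terms $\pm i/\eps$ are skew and drop out of an energy estimate.
\item The linear estimate loses only a fixed power of $\eps$, so the nonlinear terms are harmless if $N$ is large. This way of concluding is classical in singular limits, see \cite{Gue93,Gre00}.
\end{enumerate}
The basic averaging estimate, the straightening of characteristics, and the use of pseudodifferential calculus with a parameter are taken from \cite{HR16}.

\section{Proof}\label{sec.proof}
The central estimate is Lemma~\ref{lem.linear}. We deduce Theorem~\ref{thm.main} from it in Section~\ref{sec.final}, and Corollary~\ref{cor.main} in Section~\ref{sec.cor}.

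\subsection{Preliminaries}

\begin{notation}[Conventions]\leavevmode
\begin{itemize}[leftmargin=*]
\item A function of $(x,v)$, or of $x$, is called \emph{smooth} if it is bounded in $\cS^n$, or in $C^n$, uniformly in $\eps$ and in the time variables, where $n$ can be made as large as needed by increasing $m$. The number of steps below, and the number of derivatives each of them uses, depend only on $d$ and $\kappa$. This determines $m$. By \eqref{eq:KE}, any given number of time derivatives of $f$ and $P$ are smooth.
\item We write $\{\cH,g\}=\nabla_v\cH\cdot\nabla_xg-\nabla_x\cH\cdot\nabla_vg$ and $\cH_0=\frac12|v|^2+P$. We fix $\chi\in C_c^\infty(\{|v|<2\})$ with $\chi=1$ for $|v|\leq1$.
\item We work on intervals $(t_0,t_1)$ of length at most one and extend unknowns by zero to $t<t_0$. For $\gamma\geq1$ and $\sigma\in\Z$ we set
\[
\norm W_\sigma=\norm{e^{-\gamma t}W}_{L^2((t_0,t_1);H^\sigma)},\qquad \Lambda^{-1}W(t)=\int_{t_0}^te^{-(t-s)|D|}W(s)\,\rd s .
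\]
Then $\norm{\Lambda^{-1}W}_\sigma\leq\gamma^{-1}\norm W_\sigma$. Constants never depend on $\eps,t_0,t_1$, and they do not depend on $\gamma$ until it is fixed.
\item A \emph{kernel} is a function $c(t,s,x,v)$, $t_0\leq s\leq t\leq t_1$, that is smooth in $(x,v)$. It defines the operator
\[
J_cW(t,x)=\int_{t_0}^t\int_{\R^d}c(t,s,x,v)\,W\big(s,x-(t-s)v\big)\,\rd v\,\rd s .
\]
For vector-valued $c$ we write $J_c\nabla W=\sum_iJ_{c_i}\partial_iW$.
\item We write \eqref{eq:U} as $\cU[g]=\sum_\phi R_\phi(D)\int\phi g\,\rd v$. Here $\phi$ runs over the monomials in $v$ of degree at most two, $R_\phi(0)=0$, and $\sum_\phi R_\phi(k)\phi(v)=(1-ik\cdot v/|k|)^2$ for $k\neq0$.
\end{itemize}
\end{notation}

\begin{lemma}[Averaging]\label{lem.averaging}
Let $c$ be a kernel. The following bounds hold, with constants proportional to $\sup_{t,s}\norm{c}_{\cS^n}$ (plus $\sup_{t,s}\norm{\partial_sc}_{\cS^n}$ in \textup{(b)}) for some $n=n(d,\sigma)$.
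\begin{enumerate}[(a)]
\item $\norm{J_cW}_{\sigma+1}+\norm{J_{(t-s)c}W}_{\sigma+2}\leq C\norm W_\sigma$ and $\norm{J_cW}_\sigma\leq C(t_1-t_0)\norm W_\sigma$.
\item If $\partial_sc$ is a kernel, then $\norm{J_cW}_\sigma\leq C\norm{\Lambda^{-1}W}_\sigma$. If moreover $c=0$ for $s=t$, then $\norm{J_cW}_{\sigma+1}\leq C\norm{\Lambda^{-1}W}_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $c=\sum_le^{il\cdot x}c_l(t,s,v)$. With $\hat c_l$ the Fourier transform in $v$,
\[
\widehat{J_{c_l}W}(t,k)=\int_{t_0}^t\hat c_l\big(t,s,(t-s)k\big)\hat W(s,k)\,\rd s,\qquad|\hat c_l(t,s,\xi)|\leq C\jap l^{-|\sigma|-d-3}\jap\xi^{-3}.
\]
For $p\in\{0,1\}$ we have $\int_0^{t_1-t_0}s^p\jap{sk}^{-3}\rd s\leq C\min(\jap k^{-1-p},t_1-t_0)$. Young's inequality in time gives (a) for each $J_{c_l}$. Multiplication by $e^{il\cdot x}$ costs at most $C\jap l^{|\sigma|+2}$, so we can sum over $l$.

For (b), let $Z=\Lambda^{-1}W$. Then $Z(t_0)=0$, and integration by parts in $s$ gives
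\[
J_cW=Z\int c|_{s=t}\,\rd v-J_{\partial_sc}Z-J_{vc}\nabla Z+J_c|D|Z .
\]
Now apply (a). If $c|_{s=t}=0$, the first term is absent and $c/(t-s)$ is a kernel.
\end{proof}

\begin{lemma}[The symbols $\ell$ and $b$]\label{lem.symbol}
For a smooth profile $\mu$, the function $\ell_\mu$ is homogeneous of degree $-2$, holomorphic in $\lambda$, and smooth on $\Sigma$. If $\mu$ is stable, the principal branch $b=\ell_\mu^{-1/2}$ extends smoothly from $\{\Re\lambda>0\}$ to $\Sigma$, and
\begin{equation}\label{eq:b}
|b-\lambda|\leq C|k|,\qquad\Re b\geq\Re\lambda .
\end{equation}
\end{lemma}

\begin{proof}
We have $\ell_\mu=\int_0^\infty se^{-\lambda s}\hat\mu(sk)\,\rd s$. Each derivative is thus of the form $\int_0^\infty s^ne^{-\lambda s}\Phi(sk)\,\rd s$ with $\Phi$ smooth and rapidly decaying. We must bound this integral for $|(\lambda,k)|=1$ and $\Re\lambda>0$. For $|k|\geq1/2$ this is clear. For $|\lambda|\geq1/2$, integrate by parts $n+1$ times. The boundary terms are bounded, and $|\partial_s^{n+1}(s^n\Phi(sk))|\leq C|k|\jap{sk}^{-2}$ has bounded integral.

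If $\mu$ is stable, then $\Re b>0$ for $\Re\lambda>0$, and $b$ is smooth on $\Sigma$ because $\ell_\mu\neq0$. Its gradient is homogeneous of degree zero and $b(\lambda,0)=\lambda$, which gives the first bound. For fixed $k$, the function $\Re(b-\lambda)$ is therefore bounded and harmonic in $\Re\lambda>0$. It is non-negative on the boundary, hence everywhere.
\end{proof}

In the next two lemmas, $\mu(t,x,v)$ is defined for all $t\in\R$, is smooth together with its time derivatives, has density one, and does not depend on $t$ near $\pm\infty$. Outside of Section~\ref{sec.cor} we take $\mu(t)=f(\vartheta(t))$, where $\vartheta\in C^\infty(\R;I)$ is the identity on $[0,T]$ and is constant near $\pm\infty$.

Let $\cX^s$ be the space of distributions $u$ on $\R\times\T^d$ that vanish for $t<t_0$ and have finite norm
\[
\norm u_{\cX^s}=\big\||(\gamma,\tau,k)|^s\,\widehat{e^{-\gamma t}u}(\tau,k)\big\|_{L^2}.
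\]
Since $|\lambda+|k||$ is comparable to $|(\lambda,k)|$ on $\Sigma$, the map $\Lambda:\cX^{s+1}\to\cX^s$ is an isomorphism, uniformly in $\gamma$. Consider a symbol $p(t,x,\lambda,k)$ that is smooth on $\R\times\T^d\times\Sigma$, homogeneous of degree $n$ in $(\lambda,k)$, and holomorphic in $\lambda$. Set
\[
\Op(p)=e^{\gamma t}\,p(t,x,\gamma+\partial_t,-i\nabla)\,e^{-\gamma t}.
\]
By the Paley--Wiener theorem this operator is \emph{causal}: it preserves the property of vanishing before a given time. We use the following standard facts on operators with a large parameter, see \cite[App.~C]{BS07} and \cite[Sec.~18.1]{Hor85}. The proofs are the same for periodic $x$. The bounds are uniform in $\gamma\geq1$ and involve finitely many derivatives of the symbols.
\begin{enumerate}[(P1)]
\item $\Op(p):\cX^{s+n}\to\cX^s$ is bounded.
\item If $p'$ has degree $n'$, then $\Op(p)\Op(p')-\Op(pp'):\cX^{s+n+n'-1}\to\cX^s$ is bounded.
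\item (Sharp G\aa rding inequality.) If $n=1$ and $\Re p\geq0$, then $\Re\jap{\Op(p)u,u}_{\cX^0}\geq-C\norm u^2_{\cX^0}$ for $u\in\cX^1$.
\end{enumerate}
As $[\partial_x,\Op(p)]=\Op(\partial_xp)$, (P1) and (P2) remain true if all norms include a fixed number of additional $x$-derivatives. We define
\[
L=\Op\big(\ell_{\mu(t,x,\cdot)}\big).
\]

\begin{lemma}[Ellipticity and the oscillator estimate]\label{lem.L}
The following holds for $\gamma$ large enough.
\begin{enumerate}[(a)]
\item If every $\mu(t,x,\cdot)$ is non-degenerate, then $L\Lambda^2$ is invertible on $L^2((t_0,t_1);H^\sigma)$ for $\sigma\geq0$. It and its inverse are uniformly bounded for $\norm\cdot_\sigma$.
\item Let every $\mu(t,x,\cdot)$ be stable and $\eps>0$. If $Y,\Lambda Y,Q_1,Q_2\in L^2$ satisfy
\begin{equation}\label{eq:osc}
(\eps^2+L)\Lambda^2Y=Q_1+\eps\Lambda Q_2\qquad\text{for }t<t_1,
\end{equation}
then
\begin{equation}\label{eq:osc.bound}
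\norm{\Lambda^{-1}Y}_0+\eps\norm Y_0\leq\frac C\gamma\big(\norm{Q_1}_0+\norm{Q_2}_0\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\norm u_{\cX^{s-1}}\leq\gamma^{-1}\norm u_{\cX^s}$. By (P2), $\Op(1/\ell)$ is therefore a two-sided inverse of $L$ up to errors of norm $O(1/\gamma)$. A Neumann series yields a bounded causal inverse $L^{-1}:\cX^0\to\cX^{-2}$, also with $\sigma$ additional $x$-derivatives. Causal operators restrict to $(t_0,t_1)$, and (a) follows.

For (b), let $B=\Op(b)$. In the same way, $B:\cX^{s+1}\to\cX^s$ is a uniform isomorphism for $|s|\leq3$. By (P2), $L-B^{-2}=(LB^2-1)B^{-2}$ is bounded from $\cX^{-3}$ to $\cX^0$. Writing $B=\partial_t+\Op(b-\lambda)$, we get from \eqref{eq:b} and (P3) that
\begin{equation}\label{eq:accretive}
\Re\jap{Bz,z}\geq(\gamma-C)\norm z^2\geq\tfrac\gamma2\norm z^2 .
\end{equation}
Norms and scalar products without index are those of $\cX^0$.

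Assume first that \eqref{eq:osc} holds for all times, with $u=\Lambda^2Y\in\cX^{-1}$ and $Q_1,Q_2\in\cX^0$. Set
\[
z=B^{-3}u,\qquad Q_1'=Q_1-(L-B^{-2})u,\qquad Q_2'=B^{-1}\Lambda Q_2 .
\]
Then \eqref{eq:osc} reads $\eps^2B^2z+z=B^{-1}Q_1'+\eps Q_2'$. The functions $z_1=z-B^{-1}Q_1'$ and $z_2=\eps Bz$ belong to $\cX^1$ and solve
\[
Bz_1-\eps^{-1}z_2=-Q_1',\qquad Bz_2+\eps^{-1}z_1=Q_2' .
\]
Pair these equations with $z_1$ and $z_2$ and add the real parts. The terms with $\eps^{-1}$ cancel, and \eqref{eq:accretive} gives
\[
\norm z+\eps\norm{Bz}\leq\frac C\gamma\big(\norm{Q_1'}+\norm{Q_2'}\big)\leq\frac C\gamma\big(\norm{Q_1}+\norm{Q_2}+\norm z\big).
\]
We absorb the last term. Since $\norm z$ and $\norm{Bz}$ are comparable to $\norm{\Lambda^{-1}Y}$ and $\norm Y$, this is \eqref{eq:osc.bound} on $(t_0,\infty)$.

It remains to localize in time. Every element of $\cX^{-1}$ has the form $\eps\Lambda Q_2$, and
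\[
\eps^2\norm u_{\cX^{-1}}\leq\norm{(\eps^2+L)u}_{\cX^{-1}}+C\norm u_{\cX^{-3}} .
\]
So the estimate just proved shows that $\eps^2+L$ is bounded below on $\cX^{-1}$, locally uniformly in $\eps\in(0,\infty)$. It is invertible for large $\eps$, hence for all $\eps>0$ by the method of continuity. The same holds with $t_1$ in place of $t_0$, so the inverse preserves vanishing for $t<t_1$. Therefore $Y$ coincides for $t<t_1$ with the global solution obtained by extending $Q_1$ and $Q_2$ by zero.
\end{proof}

The next lemma is where the particular form of \eqref{eq:U} enters.

\begin{lemma}[Symbol of the modified closure]\label{lem.closure}
Let $\cP_\mu W=W-\sum_\phi R_\phi(D)J_{\phi\nabla_v\mu}\nabla W$, where $\mu=\mu(t,x,v)$. Then
\[
\norm{\cP_\mu W-L\Lambda^2W}_\sigma\leq C\norm{\Lambda^{-1}W}_\sigma .
\]
\end{lemma}

\begin{proof}
For $k\neq0$ put $\omega=k/|k|$, $z=\lambda/|k|$ and $y=i\omega\cdot v$. The operator $1-\sum_\phi J_{\phi\nabla_v\mu}\nabla R_\phi(D)$ has the symbol
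\[
1-\int\frac{(1-y)^2}{z+y}\,i\omega\cdot\nabla_v\mu\,\rd v
=1-\int\Big(\frac{(1+z)^2}{z+y}-2-z+y\Big)i\omega\cdot\nabla_v\mu\,\rd v=(\lambda+|k|)^2\ell_\mu .
\]
Here we integrated by parts and used $\rho_\mu=1$. For $k=0$ the symbol is $1=\lambda^2\ell_\mu$. So this operator equals $L\Lambda^2$, and it remains to bound commutators. For $c=\phi\nabla_v\mu=\sum_le^{il\cdot x}c_l$,
\[
[R_\phi(D),J_c]\nabla W=\sum_le^{il\cdot x}J_{c_l}\big(R_\phi(D+l)-R_\phi(D)\big)\nabla W .
\]
By homogeneity, $|R_\phi(k+l)-R_\phi(k)|\,|k|\leq C|l|$. We conclude by Lemma~\ref{lem.averaging}(b) and the decay of $c_l$ in $l$.
\end{proof}

\subsection{The linear response}
We next replace free transport by the flows that occur in the proof. The case $\eps=0$ is included.

\begin{lemma}[Response to a potential]\label{lem.response}
Let $\cH=\cH_0+\eps\chi(\eps^{1/4}v/4)\cH_1$ and $F=f+\eps F_1$, where $\cH_1$ is a polynomial of degree at most two in $v$. Assume that $F_1$, $\eps\partial_tF_1$ and the coefficients of $\cH_1$ and $\eps\partial_t\cH_1$ are smooth. There is $\delta=\delta(\kappa)\in(0,1]$ such that, for small $\eps\geq0$ and $(t_0,t_1)\subset(0,T)$ of length at most $\delta$, the solution of
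\begin{equation}\label{eq:h}
\partial_th+\{\cH,h\}=\nabla W\cdot\nabla_vF,\qquad h(t_0)=0,
\end{equation}
satisfies, for each monomial $\phi$ of degree at most two,
\begin{gather}
\Big\|\int\phi h\,\rd v\Big\|_\sigma\leq C\norm W_\sigma,\qquad\Big\|\int\phi h\,\rd v\Big\|_{\sigma-1}\leq C\norm{\Lambda^{-1}W}_\sigma,\label{eq:moments}\\
\norm{W-\cU[h]-L\Lambda^2W}_\sigma\leq C\big(\norm{\Lambda^{-1}W}_\sigma+\eps\norm W_\sigma\big).\label{eq:response}
\end{gather}
\end{lemma}

\begin{proof}
Let $(X,V)(s)$ be the trajectory of $\cH$, lifted to $\R^{2d}$, that passes through $(x,v)$ at time $t$. The Hamiltonian vector field is $(v,-\nabla P)+O(\eps^{1/2})$, with all derivatives in $(x,v)$. Thus $V-v$ and the derivatives of $(X,V)$ in $(x,v)$ are bounded. The mean velocity
\[
w=\frac{x-X(s)}{t-s}=\int_0^1\dot X\big(t+r(s-t)\big)\,\rd r
\]
satisfies $|\partial_vw-1|\leq C(\kappa)\delta+C\eps^{1/2}\leq1/2$ for small $\delta$ and $\eps$. So $v\mapsto w$ is a diffeomorphism of $\R^d$, and $w-v$ is bounded with its derivatives. Duhamel's formula and this change of variables give
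\begin{equation}\label{eq:straight}
\int\phi h\,\rd v=J_c\nabla W,\qquad c(t,s,x,w)=\frac{\phi(v)\,(\nabla_vF)\big(s,X(s),V(s)\big)}{\det\partial_vw}\bigg|_{v=v(w)},
\end{equation}
and $c$ is a kernel.

The acceleration $\ddot X=\partial_t\nabla_v\cH+\{\cH,\nabla_v\cH\}$ is $O(\jap v)$, with its derivatives in $(x,v)$. Hence so is $\partial_sw$. As $\partial_tF$ is smooth, $\partial_sc$ is a kernel too, and \eqref{eq:moments} follows from Lemma~\ref{lem.averaging}.

At $s=t$ we have $w=\nabla_v\cH=v+O(\eps\jap v)$, with derivatives. Thus $c|_{s=t}=\phi\nabla_vf+\eps c'$ for a kernel $c'$. We apply Lemma~\ref{lem.averaging}(a) to $\eps c'$ and the second part of Lemma~\ref{lem.averaging}(b) to $c-c|_{s=t}$. This bounds $\norm{W-\cU[h]-\cP_fW}_\sigma$ by the right side of \eqref{eq:response}. Lemma~\ref{lem.closure} completes the proof.
\end{proof}

\subsection{Existence of approximate solutions}
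We begin with the linearization of \eqref{eq:KE}, with a source and a prescribed density.

\begin{lemma}[The linearized constrained problem]\label{lem.constrained}
Let $h_0(x,v)$, $G(t,x,v)$ and $\varrho(t,x)$ be smooth, together with their time derivatives on $[0,T]$. Assume that $\varrho$ and $\rho_G$ have zero mean in $x$ and that
\begin{equation}\label{eq:compat}
\rho_{h_0}=\varrho(0),\qquad\partial_t\varrho(0)+\nabla\cdot j_{h_0}=\rho_G(0).
\end{equation}
Then there are $h$ and $W$ on $[0,T]$, smooth together with their time derivatives, such that
\[
\partial_th+\{\cH_0,h\}=\nabla W\cdot\nabla_vf+G,\qquad h(0)=h_0,\qquad\rho_h=\varrho .
\]
\end{lemma}

\begin{proof}
A solution satisfies \eqref{eq:compat} at every time, so it suffices to work on an interval of length $\delta$ and iterate. For given $W$, let $h$ solve the first two equations. As in \eqref{eq:key},
\[
\Lambda^2\rho_h=|D|^2(\cU[h]-W)+\nabla\cdot(\rho_h\nabla P)+G',\qquad G'=(\partial_t+2|D|)\rho_G-\nabla\cdot j_G .
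\]
We replace $\rho_h$ by the desired density outside of $\cU[h]$ and solve
\begin{equation}\label{eq:closed}
W-\cU[h]=|D|^{-2}\big(\nabla\cdot(\varrho\nabla P)+G'-\Lambda^2\varrho\big).
\end{equation}
The left side is affine in $W$. By \eqref{eq:response} with $\eps=0$, its linear part is $L\Lambda^2+O(1/\gamma)$. This is invertible for large $\gamma$ by Lemma~\ref{lem.L}(a). So \eqref{eq:closed} has a solution $W\in L^2_tH^\sigma$, with $\sigma$ as large as we wish. Then $h$ is smooth. Using \eqref{eq:closed} and the transport equation in turn gives the regularity in time.

The defect $e=\rho_h-\varrho$ solves $\Lambda^2e=\nabla\cdot(e\nabla P)$, and $e=\partial_te=0$ initially by \eqref{eq:compat}. Since
\begin{equation}\label{eq:defect}
\frac{\rd}{\rd t}\big(\norm{\partial_te}_{L^2}^2+\norm e_{H^1}^2\big)+4\norm{|D|^{1/2}\partial_te}^2_{L^2}\leq C\big(1+\norm P_{C^2}\big)\big(\norm{\partial_te}_{L^2}^2+\norm e_{H^1}^2\big),
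\end{equation}
Gr\"onwall's inequality gives $e=0$.
\end{proof}

From now on we drop the index $\eps$ from $\psi_\eps$, $f^1_\eps$ and $A_\eps$. We introduce the fast time $\theta=t/\eps$ and write $D_t=\partial_t+\eps^{-1}\partial_\theta$.

\begin{lemma}[Expansion to any order]\label{lem.WKB}
Let $N\geq1$. There are trigonometric polynomials in $\theta$,
\[
g=\sum_{n=0}^N\eps^ng_n(t,\theta,x,v),\qquad\varphi=\sum_{n=0}^N\eps^n\varphi_n(t,\theta,x),\qquad q=\sum_{n=0}^N\eps^nq_n(t,x),
\]
whose terms are smooth together with their $t$-derivatives on $[0,T]$, with the following properties. We have $g_0=f$, $\varphi_0=\Re(e^{i\theta}A)$ and $q_0=P$. The functions defined at $\theta=t/\eps$ by
\begin{equation}\label{eq:app}
f^a(t,x,v+\nabla\varphi)=\chi(\eps^{1/4}v)\,g(t,\theta,x,v),\qquad U^a=q-D_t\varphi-\tfrac12|\nabla\varphi|^2
\end{equation}
satisfy the Vlasov equation and the initial condition in \eqref{eq:VP} up to $O(\eps^N\jap v^{-d-1})$, and the Poisson equation up to $O(\eps^N)$.
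\end{lemma}

\begin{proof}
We construct formal power series, treating $\psi$ and $f^1$ as parameters. A bar denotes the mean in $\theta$ and a tilde the remaining part. We require $\bar\varphi=0$. After the shift of $v$ in \eqref{eq:app}, the Vlasov equation becomes
\begin{equation}\label{eq:V}
D_tg+\big\{\tfrac12|v|^2+v\cdot\nabla\varphi+q,\ g\big\}=0. \tag{V}
\end{equation}
The Poisson equation becomes $\rho_g=\varrho$, where
\[
\varrho:=1+\eps\Delta\partial_\theta\varphi+\eps^2\Delta\big(\partial_t\varphi+\tfrac12|\nabla\varphi|^2-q\big).
\]
The coefficient $\varrho_n$ involves only terms of index less than $n$. We also impose the oscillating part of the continuity equation, written with the desired density:
\begin{equation}\label{eq:C}
\big[D_t\varrho+\nabla\cdot(j_g+\varrho\nabla\varphi)\big]^\sim=0. \tag{C}
\end{equation}
At $t=\theta=0$ we ask, in the sense of Taylor series, that
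\begin{equation}\label{eq:I}
g(x,v)=(f(0)+\eps f^1)(x,v+\nabla\varphi-\nabla\psi),\qquad\varrho=1+\eps\rho_{f^1}. \tag{I}
\end{equation}
Let $(\mathrm V_n)$ and $(\mathrm C_n)$ be the coefficients of $\eps^n$. Once all terms of index at most $n$ are known, we define $\tilde g_{n+1}$ by the oscillating part of $(\mathrm V_n)$. It has the form
\begin{equation}\label{eq:gtilde}
\partial_\theta\tilde g_{n+1}=-\{v\cdot\nabla\varphi_n,f\}+\text{terms not involving }\varphi_n .
\end{equation}
The unknown $\varphi_{n+1}$ enters $(\mathrm C_{n+1})$ only through $(1+\partial_\theta^2)\Delta\varphi_{n+1}$, which has no first harmonic $e^{\pm i\theta}$. At stage $n$ we choose $g_n,\varphi_n,q_n$ such that the following hold:
\begin{itemize}
\item the mean of $(\mathrm V_n)$, and $\rho_{g_n}=\varrho_n$,
\item $(\mathrm C_n)$, and the first harmonic of $(\mathrm C_{n+1})$,
\item the conditions \eqref{eq:I} for $g_n$ and for $\varrho_{n+1}$.
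\end{itemize}

\emph{Stage $0$.} For a function $\zeta(x)$, the current of $\{v\cdot\nabla\zeta,f\}$ is $(\nabla\zeta\cdot\nabla)j_f+(j_f\cdot\nabla)\nabla\zeta+j_f\Delta\zeta$. Since $\nabla\cdot j_f=0$, we get
\begin{equation}\label{eq:current}
\nabla\cdot j_{\{v\cdot\nabla\zeta,f\}}=2\nabla\cdot\big((j_f\cdot\nabla)\nabla\zeta\big).
\end{equation}
With the stated $g_0,\varphi_0,q_0$, the mean of $(\mathrm V_0)$ is \eqref{eq:KE}, and $(\mathrm C_0)$ is $(1+\partial_\theta^2)\Delta\varphi_0=0$. Moreover $\tilde g_1=\{v\cdot\nabla\partial_\theta\varphi_0,f\}$. By \eqref{eq:current}, the first harmonic of $(\mathrm C_1)$ is
\[
2\partial_\theta\big[\partial_t\Delta\varphi_0+\nabla\cdot((j_f\cdot\nabla)\nabla\varphi_0)\big]=0,
\]
which holds by \eqref{eq:envelope}. The conditions \eqref{eq:I} hold by the choice of $A(0)$.

\emph{Stage $n\geq1$.} Integrate the oscillating part of $(\mathrm V_{n-1})$ in $v$ and compare with $(\mathrm C_{n-1})$. As $\rho_{g_i}=\varrho_i$ for $i<n$, this gives $\rho_{\tilde g_n}=\tilde\varrho_n$.

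Next, $(\mathrm C_n)$ equates $(1+\partial_\theta^2)\Delta\varphi_n$ with a known divergence. This divergence has no mean in $\theta$ and, by the previous stage, no first harmonic. So $(\mathrm C_n)$ determines $\varphi_n$ up to a term $\Re(e^{i\theta}A_n(t,x))$.

The mean of $(\mathrm V_n)$ does not involve $\varphi_n$, because $\bar\varphi_n=0$. Together with the density condition it reads
\begin{equation}\label{eq:mean}
\partial_t\bar g_n+\{\cH_0,\bar g_n\}=\nabla q_n\cdot\nabla_vf+G_n,\qquad\rho_{\bar g_n}=\bar\varrho_n .
\end{equation}
Here $G_n$ is a known sum of Poisson brackets, so $\iint G_n=0$. By \eqref{eq:I},
\[
\bar g_n(0)=\nabla\Re A_n(0)\cdot\nabla_vf(0)+\text{known terms}.
\]
The density of this function is $(\varrho_n-\tilde\varrho_n)|_{t=\theta=0}=\bar\varrho_n(0)$, by the condition on $\varrho_n$ from the previous stage. The divergence of its current is $-\Delta\Re A_n(0)$ plus a known divergence. So we can choose $\Re A_n(0)$ such that \eqref{eq:compat} holds. Lemma~\ref{lem.constrained} then solves \eqref{eq:mean}.

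Finally, consider how $A_n$ enters $(\mathrm C_{n+1})$. It does so through $2\partial_t\partial_\theta\Delta\varphi_n$, through $\nabla\cdot j_{\tilde g_{n+1}}$, and through products of derivatives of $\Re(e^{i\theta}A_n)$ and $\varphi_0$. These products contain only the harmonics $0$ and $\pm2$. By \eqref{eq:gtilde} and \eqref{eq:current}, the first harmonic of $(\mathrm C_{n+1})$ is thus \eqref{eq:envelope} for $A_n$, with a known source of zero mean. We solve it with $\Im A_n(0)$ chosen such that \eqref{eq:I} holds for $\varrho_{n+1}$. This is possible because, at $t=\theta=0$, $\varrho_{n+1}$ is $-\Delta\Im A_n(0)$ plus a known Laplacian. This completes stage $n$.

Truncating the series at order $N$ leaves errors $O(\eps^N)$. The cutoff $\chi$ and the remainder $f^{\rm r}_\eps$ contribute $O(\eps^N\jap v^{-d-1})$ if $m$ is large enough.
\end{proof}

\subsection{Linear stability}
We introduce the oscillation-centre variables $(y,\eta)$ by
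\begin{equation}\label{eq:frame}
y=\Upsilon(t,x):=x-\eps\Im(e^{it/\eps}\nabla A),\qquad v=(\partial_x\Upsilon)^{\mathsf T}\eta+\nabla\varphi .
\end{equation}
For small $\eps$ this is a canonical transformation, with generating function $\eta\cdot\Upsilon+\varphi$. We have $\partial_t\Upsilon=-\nabla\varphi_0+O(\eps)$. The Hamiltonian $\frac12|v|^2+U^a$ therefore becomes
\begin{equation}\label{eq:newH}
\tfrac12|(\partial_x\Upsilon)^{\mathsf T}\eta|^2+\big((\partial_x\Upsilon)^{\mathsf T}\eta\big)\cdot\nabla\varphi+q+\eta\cdot\partial_t\Upsilon=\tfrac12|\eta|^2+P(t,y)+\eps\cH_1 ,
\end{equation}
and $f^a$ becomes $F(t,y,\eta)=f(t,y,\eta)+\eps F_1$. Here $\cH_1$ and $F_1$ are as in Lemma~\ref{lem.response}.

In the region $\Omega=\{|\eta|\leq3\eps^{-1/4}\}$, the vector field of \eqref{eq:newH}, the map \eqref{eq:frame} and its inverse are uniformly Lipschitz in the phase-space variables, and $|\dot\eta|\leq C$. On the support of $F$ we have $|\eta|\leq2\eps^{-1/4}+1$. So a trajectory that meets this support stays in $\Omega$ throughout $[0,T]$. In particular, inserting the cutoff of Lemma~\ref{lem.response} in \eqref{eq:newH} does not affect it.

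Let $Z^a(s;t,x,v)$ be the flow of $\frac12|v|^2+U^a$. The density produced by a perturbation $W$ of the potential is, to first order,
\begin{equation}\label{eq:K}
\cK W(t,x)=\int_0^t\int_{\R^d}(\nabla W\cdot\nabla_vf^a)\big(s,Z^a(s;t,x,v)\big)\,\rd v\,\rd s .
\end{equation}
Only velocities $|v|\leq C\eps^{-1/4}$ contribute, and the flow preserves volume. Hence
\begin{equation}\label{eq:K.crude}
\norm{\cK W(t)}_{L^p}\leq C\eps^{-d}\int_0^t\norm{\nabla W(s)}_{L^p}\,\rd s,\qquad p\in\{2,\infty\}.
\end{equation}

\begin{lemma}[Stability with polynomial loss]\label{lem.linear}
There is $K_0=K_0(d,\kappa)\geq2$, independent of $N$, such that for small $\eps$, all $T'\leq T$ and all $W$ with bounded Laplacian,
\[
\norm{\Delta W}_{L^\infty((0,T')\times\T^d)}\leq C\eps^{-K_0}\norm{\eps^2\Delta W+\cK W}_{L^\infty((0,T')\times\T^d)} .
\]
\end{lemma}

\begin{proof}
Write $-\eps^2\Delta W=\cK W+r$. We first assume that $W=0$ for $t<t_0$ and show, for $t_1-t_0\leq\delta$, that
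\begin{equation}\label{eq:short}
\norm{\Delta W}_{L^2((t_0,t_1)\times\T^d)}\leq C\eps^{-5}\norm r_{L^2((t_0,t_1)\times\T^d)} .
\end{equation}

\emph{Step 1: The equation in the moving frame.} Let $W'$ be $W\circ\Upsilon^{-1}$ minus its mean, and let $h(t,y,\eta)$ solve \eqref{eq:h} with potential $W'$. Poisson brackets are invariant under \eqref{eq:frame}, so $\cK W=\det(\partial_x\Upsilon)\,\rho_h\circ\Upsilon$. Transforming the Laplacian, we obtain
\begin{equation}\label{eq:Poisson.new}
-\eps^2\nabla\cdot(\Gamma\nabla W')=\rho_h+r',\qquad\Gamma\circ\Upsilon=\frac{\partial_x\Upsilon(\partial_x\Upsilon)^{\mathsf T}}{\det\partial_x\Upsilon},\qquad r'\circ\Upsilon=\frac r{\det\partial_x\Upsilon}.
\end{equation}
Both $(\Gamma-1)/\eps$ and $(\rho_F-1)/\eps$ are smooth, and $\rho_h$ has zero mean. Set
\[
Y=\eps^{-2}|D|^{-2}\rho_h,\qquad\cN=\norm{\Lambda^{-1}Y}_0+\eps\norm Y_0+\eps^{-2}\norm r_0 .
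\]
By \eqref{eq:Poisson.new},
\[
W'-Y=|D|^{-2}\nabla\cdot\big((\Gamma-1)\nabla W'\big)+\eps^{-2}|D|^{-2}r' .
\]
The first term has norm at most $C\eps\norm{W'}_0\leq C\eps\norm Y_0+C\eps\norm{W'-Y}_0$. For small $\eps$ we conclude that
\begin{equation}\label{eq:WY}
\norm{W'-Y}_0+\norm{\Lambda^{-1}W'}_0+\eps\norm{W'}_0\leq C\cN .
\end{equation}

\emph{Step 2: The damped identity.} The function $h$ is supported in $\Omega$. Taking moments of its equation gives
\[
\partial_t\rho_h+\nabla\cdot j_h=\eps\nabla\cdot M_1,\qquad\partial_tj_h+\nabla\cdot S_h=-\rho_F\nabla W'+\eps\nabla\cdot M_2+M_3 ,
\]
where
\[
M_1=-\int\nabla_\eta\cH_1\,h\,\rd\eta,\quad M_2=-\int\eta\otimes\nabla_\eta\cH_1\,h\,\rd\eta,\quad M_3=-\int\nabla_y(P+\eps\cH_1)\,h\,\rd\eta .
\]
These are combinations, with smooth coefficients, of moments of $h$ of order at most two. By \eqref{eq:moments} and \eqref{eq:WY},
\[
\norm{M_i}_{-1}+\eps\norm{M_i}_0\leq C\cN .
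\]
The computation that led to \eqref{eq:key} now yields
\[
\eps^2\Lambda^2Y+W'-\cU[h]=Q_0+\eps\Lambda Q_2,
\]
with $Q_2=|D|^{-2}\nabla\cdot M_1$ and
\[
Q_0=|D|^{-2}\nabla\cdot\big((\rho_F-1)\nabla W'+\eps|D|M_1-\eps\nabla\cdot M_2-M_3\big).
\]
Thus $\norm{Q_0}_0+\norm{Q_2}_0\leq C\cN$. By \eqref{eq:response}, \eqref{eq:WY} and the boundedness of $L\Lambda^2$, we also have
\[
\norm{W'-\cU[h]-L\Lambda^2Y}_0\leq C\cN .
\]
So $Y$ solves \eqref{eq:osc} with $\norm{Q_1}_0+\norm{Q_2}_0\leq C\cN$. Moreover $\Lambda Y\in L^2$, by the equation for $\partial_t\rho_h$. Lemma~\ref{lem.L}(b) gives
\[
\norm{\Lambda^{-1}Y}_0+\eps\norm Y_0\leq\frac C\gamma\,\cN .
\]
We now fix $\gamma$ large, independently of $\eps$, and get $\cN\leq C\eps^{-2}\norm r_0$. Consequently $\norm{\rho_h}_0\leq C\norm{W'}_0\leq C\eps^{-3}\norm r_0$. This bounds $\cK W$ and proves \eqref{eq:short}.

\emph{Step 3: Iteration.} For general $W$, split $(0,T')$ into at most $\lceil\kappa/\delta\rceil$ intervals of length at most $\delta$. On each of them, apply \eqref{eq:short} to $\mathbf 1_{t>t_0}W$, with $r$ replaced by $r+\cK(\mathbf 1_{t<t_0}W)$. Bound the added term by \eqref{eq:K.crude}. This gives
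\[
\norm{\Delta W}_{L^2_{t,x}}\leq C\eps^{-(d+5)\lceil\kappa/\delta\rceil}\norm r_{L^2_{t,x}} .
\]
Finally, \eqref{eq:K.crude}, the bound $\norm{\nabla W}_{L^\infty}\leq C\norm{\Delta W}_{L^{2d}}$ and H\"older's inequality give
\[
\eps^2\norm{\Delta W}_{L^\infty_{t,x}}\leq\norm r_{L^\infty_{t,x}}+C\eps^{-d}\norm{\Delta W}_{L^2_{t,x}}^{1/d}\norm{\Delta W}_{L^\infty_{t,x}}^{1-1/d}.
\]
The lemma follows from the last two estimates.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm.main}}\label{sec.final}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $K=K_0+d+1$ and $N=3K+2$. Let $(f^a,U^a)$ be given by Lemma~\ref{lem.WKB}, and set
\[
W=U_\eps-U^a,\qquad\nu(t)=\sup_{0\leq s\leq t}\norm{\Delta W(s)}_{L^\infty}.
\]
The function $\nu$ is continuous and $\nu(0)\leq C\eps^{N-2}$. Consider a time $t\leq T$ up to which $f_\eps$ exists and for which $\nu=\nu(t)\leq\eps^{2K+1}$. By elliptic regularity, $\norm{\nabla W}_{C^{1/2}}\leq C\nu$ on $[0,t]$.

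The difference $f_\eps-f^a$ is initially $O(\eps^N\jap v^{-d-1})$ and satisfies
\[
(\partial_t+v\cdot\nabla_x-\nabla U_\eps\cdot\nabla_v)(f_\eps-f^a)=\nabla W\cdot\nabla_vf^a+O(\eps^N\jap v^{-d-1}).
\]
We integrate along the exact flow $Z_\eps$. Since $|\nabla U_\eps|\leq C/\eps$, the weight $\jap v$ changes at most by a factor $C/\eps$ along it. Thus
\begin{equation}\label{eq:diff}
|f_\eps-f^a|\leq C\eps^{-d-1}(\nu+\eps^N)\jap v^{-d-1},\qquad-\eps^2\Delta W=\cK_\eps W+O(\eps^{N-d-1}),
\end{equation}
where $\cK_\eps$ is defined as in \eqref{eq:K}, with $Z_\eps$ in place of $Z^a$.

We compare $\cK_\eps$ with $\cK$. In the variables \eqref{eq:frame}, the two vector fields differ by a force of size $C\nu$. Take the two trajectories through a given point. If one of them meets the support of $f^a$, then both stay in $\Omega$. By Gr\"onwall's inequality, their distance is then at most $C\nu$. The two integrands therefore differ by at most $C\nu^{3/2}$, and both vanish unless $|v|\leq C\eps^{-1/4}$. So $|\cK_\eps W-\cK W|\leq C\eps^{-d}\nu^{3/2}$. Lemma~\ref{lem.linear} gives
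\[
\nu\leq C\eps^{-K}\big(\nu^{3/2}+\eps^N\big)\leq C\eps^{1/2}\,\eps^{2K+1}.
\]
For small $\eps$ this improves the assumed bound on $\nu$. By continuity and Remark~\ref{rmk.direct}, $f_\eps$ exists on $[0,T]$ and $\nu(T)\leq\eps^{2K+1}$. By \eqref{eq:app}, the pair $(f^a,U^a)$ satisfies \eqref{eq:conv.f} and \eqref{eq:conv.U}. By \eqref{eq:diff} and the bound on $\nu$, so does $(f_\eps,U_\eps)$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor.main}}\label{sec.cor}

\begin{proof}
The function $f_0(x,v)=f^{\rm in}(x,v+\nabla\psi)$ satisfies (i) and (ii), and $\nabla\cdot j_{f_0}=0$. It suffices to show that, for each $m$, \eqref{eq:KE} has a stable solution in $C^0((-T,T);\cS^m)$ with $f(0)=f_0$, for some $T>0$. We then apply Theorem~\ref{thm.main} on a shorter interval, with $\kappa=1+\norm{\nabla^2P(0)}_{L^\infty}$. By the symmetry $(t,v)\mapsto(-t,-v)$, we may restrict to $t\geq0$.

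\smallskip\noindent\underline{Existence:} Let $n$ be a large even integer. By (i), $f_0$ is non-degenerate. By Lemmas~\ref{lem.L}(a) and~\ref{lem.closure}, we can fix $\gamma$ such that $\cP_{f_0}$ is invertible on $L^2((0,T);H^\sigma)$ for $\sigma\in\{0,n\}$, uniformly in $T\leq1$. For real $P$ with $\norm P_n\leq1$, let $f_P$ solve the Vlasov equation with potential $P$ and datum $f_0$. The equation $P=\cU[f_P]$ is equivalent to
\begin{equation}\label{eq:fixed}
P=\cP_{f_0}^{-1}\sum_\phi R_\phi(D)E_\phi(P),\qquad E_\phi(P)=\int\phi f_P\,\rd v-J_{\phi\nabla_vf_0}\nabla P .
\end{equation}
We claim that, on this ball and for small $T$,
\begin{equation}\label{eq:contraction}
\norm{E_\phi(P)-E_\phi(P')}_0\leq CT^{1/2}\norm{P-P'}_0,\qquad\norm{E_\phi(P)}_n\leq CT^{1/2}.
\end{equation}

The flow of $P$ differs from the free flow by $O(T^{1/2})$, with $n-d-2$ derivatives. The difference $f_P-f_{P'}$ is transported by this flow, with source $\nabla(P-P')\cdot\nabla_vf_{P'}$. Formula \eqref{eq:straight} needs no regularity in time, and it applies with a kernel $\phi\nabla_vf_0+O(T^{1/2})$. The first bound follows from Lemma~\ref{lem.averaging}(a).

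For the second bound we may assume that $P$ is $C^\infty$. We consider the system satisfied by all derivatives, as in \cite{EH23}. By the Leibniz rule, $\mathbf F=(\partial^\alpha_{x,v}f_P)_{|\alpha|\leq n}$ solves
\[
(\partial_t+v\cdot\nabla_x-\nabla P\cdot\nabla_v)\mathbf F=\mathbf M\mathbf F+\sum_{n/2<|\beta|\leq n}\mathbf c_\beta\nabla\partial^\beta P .
\]
The matrix $\mathbf M(t,x)$ contains at most $n/2+1$ derivatives of $P$, and $\mathbf c_\beta$ contains at most $n/2$ derivatives of $f_P$. For large $n$, both are thus regular enough for Lemma~\ref{lem.averaging} with $\sigma=0$ and $\sigma=-1$. For $|\beta|=n$, the only non-zero row of $\mathbf c_\beta$ is the one of $\partial_x^\beta f_P$, and it equals $\nabla_vf_P$. The resolvent of $\mathbf M$ along the flow is $1+O(T^{1/2})$. For $|\alpha|=n$, Duhamel's formula and the change of variables in \eqref{eq:straight} therefore give
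\[
\partial_x^\alpha\int\phi f_P\,\rd v=J_{\phi\nabla_vf_0}\nabla\partial^\alpha P+T^{1/2}\sum_{|\beta|=n}J_{c_\beta}\nabla\partial^\beta P+\sum_{|\beta|<n}J_{c_\beta}\nabla\partial^\beta P+O(1).
\]
The kernels $c_\beta$ are uniformly bounded, and the last term is the bounded contribution of $f_0$. The commutator $[\partial^\alpha,J_{\phi\nabla_vf_0}]\nabla P$ has the same form as the second sum. Lemma~\ref{lem.averaging}(a) now proves \eqref{eq:contraction}.

The ball is complete for $\norm\cdot_0$, so \eqref{eq:fixed} has a solution for small $T$. By \eqref{eq:key}, $e=\rho_{f_P}-1$ solves $\Lambda^2e=\nabla\cdot(e\nabla P)$ with zero Cauchy data. Hence $e=0$ by \eqref{eq:defect}. So $f=f_P$ solves \eqref{eq:KE}, and it belongs to $C^0([0,T];\cS^m)$ if $n$ is large enough.

\smallskip\noindent\underline{Stability:} Let $\mu=f(t,x,\cdot)$ with $t$ small. By compactness, $\mu$ is non-degenerate. We define $b=\ell_\mu^{-1/2}$ on $\Sigma$ by continuity from $t=0$. As in Lemma~\ref{lem.symbol}, $|b-\lambda|\leq C|k|$. It suffices to show that
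\begin{equation}\label{eq:boundary}
\Re b(i\tau,\omega)\geq0\qquad\text{for }\tau\in\R,\ |\omega|=1 .
\end{equation}
Indeed, the maximum principle then gives $\Re b\geq\Re\lambda$, so that $\ell_\mu=b^{-2}\notin(-\infty,0]$ for $\Re\lambda>0$.

On any bounded range of $\tau$, (i) gives \eqref{eq:boundary} with strict inequality at $t=0$, and hence for small $t$. For large $|\tau|$, $\Im b$ has the sign of $\tau$. Let $\mu_\omega(s)$ be the integral of $\mu$ over the hyperplane $\omega\cdot v=s$. Then $\ell_\mu(\lambda,\omega)=-i\int\mu_\omega'(s)(\lambda+is)^{-1}\rd s$, and the Plemelj formula gives
\begin{equation}\label{eq:Plemelj}
2\Re b\,\Im b=\Im\frac1{\ell_\mu}=\frac{\pi\mu_\omega'(-\tau)}{|\ell_\mu|^2}\qquad\text{at }\lambda=i\tau .
\end{equation}
So for large $|\tau|$, \eqref{eq:boundary} is equivalent to $s\mu'_\omega(s)\leq0$ at $s=-\tau$.

Write $f(t)=f_0(X,V)$, where $(X,V)$ is the backward flow. We have $\partial_v(X,V)=(0,1)+O(t)$ and $\partial_v^2(X,V)=O(t)$. By (ii),
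\[
\Delta_vf(t)\geq\big(\Delta_vf_0-Ct|\nabla_{x,v}f_0|-Ct|\nabla^2_{x,v}f_0|\big)(X,V)\geq0
\]
for small $t$ and all $v$ outside a fixed ball. Therefore $\mu_\omega$ is convex for large $|s|$. Since it tends to zero at infinity, $s\mu_\omega'(s)\leq0$ there.
\end{proof}

\begin{remark}[Temperature gradients destroy stability]\label{rmk.temperature}
Condition (i) alone does not propagate stability. Let $d=1$ and $f_0=(2\pi\Theta)^{-1/2}e^{-v^2/(2\Theta)}$ with a smooth non-constant temperature $\Theta(x)>0$. The existence proof above applies. For small $t>0$ we have $\partial_vX\leq-t/2$ and
\[
\partial_v\log f(t,x,v)=\partial_vX\,\frac{\Theta'(X)}{2\Theta(X)^2}\,v^2+O(\jap v).
\]
As $v\to\infty$, the point $X$ winds around the torus infinitely often. So $\partial_vf>0$ for arbitrarily large $v$. By \eqref{eq:b} and \eqref{eq:Plemelj}, $f(t,x,\cdot)$ is not stable.
\end{remark}

\end{document}
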